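\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Exl}[Thm]{Example}
\newtheorem{Question}[Thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zh}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\dimltc}{\dim_{\mathrm{LTC}}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\dstab}{d_{\mathrm{stab}}}
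\newcommand{\step}[1]{\smallskip\noindent\textit{Step (#1).}}

\title{Long thin covers for actions of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every action, free or not, of a virtually solvable group $G$ of finite Hirsch length on a finite dimensional space $X$ has a crossed product of finite nuclear dimension. Among virtually solvable groups, the condition on the Hirsch length is also necessary. The main step is the sharp bound $\dim(X)+h(G)$ for the long thin covering dimension of Hirshberg and Wu. As applications, we prove one direction of a conjecture of Eckhardt and Wu for virtually solvable groups, and we show that all Borel actions of the groups above are hyperfinite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finite nuclear dimension, in the sense of Winter and Zacharias (\cite{WZ}), is the regularity hypothesis under which simple nuclear $C^*$-algebras are classified, and much effort has gone into verifying it for crossed products. For free actions on finite dimensional spaces, a great deal is known. Toms and Winter treated minimal homeomorphisms (\cite{TW13}), and Rokhlin dimension handles free actions of finitely generated nilpotent groups (\cite{Sza,SWZ}). For free minimal actions, almost finiteness covers elementary amenable groups (\cite{KN}) and, by a recent preprint of Glasner and Liu, all amenable groups (\cite{GL}).

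Much less is known once stabilizers are allowed. Hirshberg and Wu settled the case of $\Z$ in \cite{HW17}. In \cite{HW} they introduced the long thin covering dimension $\dimltc(\alpha)$ of an action $\alpha\colon G\curvearrowright X$, and proved that
\begin{equation}\label{eq:HW}
\dimnuc(A\rtimes G)+1\le(\asdim(X,\mathcal E_\alpha)+1)(\dimltc(\alpha)+1)(\dstab+1)
\end{equation}
for $C_0(X)$-algebras $A$ with a compatible action. Here $\mathcal E_\alpha$ is the coarse structure of the orbits and $\dstab$ accounts for the stabilizers. To use \eqref{eq:HW}, one has to know that its right hand side is finite. For $G$ finitely generated and virtually nilpotent, with degree of growth $d(G)$, they showed that $\dimltc(\alpha)+1\le 3^{d(G)}(\dim(X)+1)$, and obtained
\begin{equation}\label{eq:HWnil}
\dimnuc(C_0(X)\rtimes G)\le 2\cdot h(G)!\cdot 9^{d(G)}(\dim(X)+1)^2 ,
\end{equation}
where $h(G)$ is the Hirsch length. Their estimate for $\dimltc$ rests on polynomial growth.

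For solvable groups of exponential growth, the known results on non-free actions concern special cases. These include profinite actions of certain wreath products (\cite[Section 11]{HW}, see also \cite{GGGKN}), and the action on a point, that is, the group $C^*$-algebra. Eckhardt and Wu (\cite{EW}) proved that $\dimnuc(C^*(G))<\infty$ for virtually polycyclic groups and for some further examples. They conjectured that, for finitely generated elementary amenable groups, this holds exactly when $h(G)<\infty$. To our knowledge, the case of arbitrary actions was open even for polycyclic groups.

\subsection{The main results}

Let $G$ be a countable virtually solvable group with $h=h(G)<\infty$, acting on a locally compact Hausdorff space $X$ of covering dimension $d<\infty$. We prove in Theorem \ref{thm:ltc} that
\begin{equation}\label{eq:main1}
\dimltc(\alpha)\le d+h\qquad\text{and}\qquad\asdim(X,\mathcal E_\alpha)\le h .
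\end{equation}
The first bound is attained for all $d$ and $h$ (Example \ref{ex:sharp}). We also bound $\dstab$ when $A=C_0(X)$, and conclude in Theorem \ref{thm:nuc} that
\begin{equation}\label{eq:main2}
\dimnuc(C_0(X)\rtimes G)+1\le 2(h+1)^{2k+1}(d+h+1).
\end{equation}
Here $k$ is the length of a suitable normal series. One can take $k=2l+1$ if $G$ has a finite index subgroup of derived length $l$.

No assumption is made on the action, and $G$ need not be finitely generated. The results cover virtually polycyclic groups, the Baumslag--Solitar groups $BS(1,n)$, and $\Q\rtimes\Z$. The proofs also apply to $F\wr Q$, where $F$ is any finite group and $Q$ is one of these groups. In the virtually nilpotent case, \eqref{eq:main1} replaces the factor $9^{d(G)}(d+1)^2$ in \eqref{eq:HWnil} by $(h+1)(d+h+1)$. There are several further consequences.

\begin{itemize}
\item A virtually solvable group has finite Hirsch length if and only if all of its actions on finite dimensional spaces have crossed products of finite nuclear dimension (Corollary \ref{cor:iff}).
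\item All twisted group $C^*$-algebras of $G$ have finite nuclear dimension. This proves, for virtually solvable groups, the implication from finite Hirsch length to finite nuclear dimension in the conjecture of Eckhardt and Wu.
\item Topologically free minimal actions of $G$ on finite dimensional compact metrizable spaces have classifiable crossed products (Corollary \ref{cor:class}). Essential freeness is not required, so all allosteric actions of $G$ on such spaces are included.
\item Every Borel action of $G$ has Borel asymptotic dimension at most $h$, and is therefore hyperfinite (Corollary \ref{cor:borel}).
\end{itemize}

The last item should be compared with the work of Conley, Jackson, Marks, Seward and Tucker-Drob (\cite{CJMST}), which is the closest predecessor of \eqref{eq:main1} outside polynomial growth. They bounded the Borel asymptotic dimension of \emph{free} actions of a class that contains $\Z_2\wr\Z$ and the virtually solvable groups of finite Pr\"ufer rank. They did the same for the dynamic asymptotic dimension of free actions on zero dimensional spaces, and they proved hyperfiniteness for all actions of polycyclic groups.

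Our results have three limitations. We use \eqref{eq:HW} as an input, and do not improve it for general groups. We expect the optimal form of \eqref{eq:main2} to be $\dimnuc(C_0(X)\rtimes G)\le d+h$, and we have not proved this. Finally, our methods do not reach all elementary amenable groups of finite Hirsch length. See Questions \ref{q:1} and \ref{q:2}.

\subsection{Ideas behind the main theorem}

We prove \eqref{eq:main1} by induction along a normal series. If $N$ is normal in $G$, one would like to let $G/N$ act on $X/N$, but this quotient is rarely Hausdorff. We use instead the spectrum $\Omega$ of the algebra of asymptotically $N$-invariant sequences of continuous functions. Such algebras are familiar from the theory of Rokhlin dimension (\cite{SWZ}). Long thin covers for $N$ show that $\dim(\Omega)\le d+h(N)$. The inductive hypothesis for $G/N$ acting on $\Omega$ then gives a cover with $d+h(N)+h(G/N)+1$ colors. Since that hypothesis concerns all actions, we never need to identify a stabilizer.

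To pull this cover back to $X$, we need covers which are arbitrarily long in the direction of $N$ and are separated by a fixed finite subset of $G$. The number of colors may be large, but it must not depend on the length. We reduce this to a coloring problem for a single element of $G$. For torsion-free abelian $N$, we solve it by a packing argument modeled on \cite[Sections 5 and 6]{CJMST}. For torsion $N$, packing gives too many colors. We remove them one at a time, by a standard device from distributed graph coloring (cf.\ \cite{Lin}), and give up some invariance at each step.

The bound on $\dstab$ follows the strategy of \cite{EM,EW}: fiber the algebra of a normal subgroup over its center, and apply \eqref{eq:HW}. The difference is that \eqref{eq:main1} lets us apply \eqref{eq:HW} to every quotient in the series.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects background. Section \ref{sec:tame} introduces a form of the long thin covering dimension which is uniform over all actions of a group. Section \ref{sec:GP} provides the topological tools. The base case of the induction is in Section \ref{sec:Z}, and the inductive step is in Section \ref{sec:ext}. Section \ref{sec:nuc} treats nuclear dimension.

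\section{Preliminaries}\label{sec:prelim}

Apart from Pontryagin duals, all groups are countable and discrete. We write $L\Subset G$ if $L$ is a finite subset of $G$. A \emph{scale} is a finite symmetric subset containing $e$. If $G$ acts on $X$, we write $LY=\{gy\colon g\in L,\ y\in Y\}$ for $Y\subseteq X$. A set $Y$ is \emph{$T$-independent} if $TY\cap Y=\varnothing$. The \emph{$L$-components} of $Y$ are the components of the graph on $Y$ that joins $y$ to $gy$ whenever $g\in L$ and $y,gy\in Y$.

A \emph{$(G,d)$-space} is a compact Hausdorff $G$-space of covering dimension at most $d$. The one-point compactification of a locally compact Hausdorff space $X$ is denoted by $X^+$. It satisfies $\dim(X^+)\le\dim(X)$ when $X\ne\varnothing$ (\cite[Appendix A]{HW}).

\subsection{Covering dimension}

We use the following classical facts.

\begin{Lemma}[{\cite[Chapter 1]{Eng}}]\label{lem:dim}
Let $X$ be a separable metrizable space.
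\begin{enumerate}
\item Dimension does not increase on passing to subspaces. A countable union of $F_\sigma$ subsets of dimension at most $n$ has dimension at most $n$.
\item If $0\le\dim(X)<\infty$, there is a zero dimensional $F_\sigma$ set $F\subseteq X$ with $\dim(X\setminus F)\le\dim(X)-1$.
\item If $F\subseteq X$ and $\dim(F)\le0$, then $X$ has a countable base of open sets whose boundaries miss $F$.
\item If $X$ has a base of clopen sets, then there is a clopen set between any closed set and any open set containing it.
\end{enumerate}
\end{Lemma}

\subsection{Long thin covers}

\begin{Def}[{\cite[Definition 5.1]{HW}}]
Let $\alpha$ be an action of $G$ on a locally compact Hausdorff space $X$. Then $\dimltc(\alpha)\le n$ means the following. Given $L\Subset G$ and a compact set $K\subseteq X$, there is $M$ such that, for every finite open cover $\cV$ of $X$, one can find a family $\cU$ of open sets and locally constant maps $\Lambda_U\colon U\to X$, for $U\in\cU$, with these properties:
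\begin{itemize}
\item[(Lo)] each set $Lx$ with $x\in K$ lies in a member of $\cU$;
\item[(Mu)] no point lies in more than $n+1$ members of $\cU$;
\item[(Eq)] $\Lambda_U(gx)=g\Lambda_U(x)$ whenever $g\in L$ and $x,gx\in U$;
\item[(Th)] each set $\Lambda_U^{-1}(y)\cup\{y\}$ lies in a member of $\cV$;
\item[(Ca)] each $\Lambda_U$ takes at most $M$ values.
\end{itemize}
\end{Def}

The coarse structure $\mathcal E_\alpha$ is generated by the sets $\{(gx,x)\colon g\in L,\ x,gx\in K\}$, with $L$ finite and $K$ compact. In particular, $\asdim(X,\mathcal E_\alpha)\le n$ provided that for each scale $L$ there are $B\Subset G$ and a cover of $X$ by $n+1$ sets, all of whose $L$-components lie in sets of the form $Bx$.

\begin{Thm}[{\cite[Theorem 10.2]{HW}}]\label{thm:HW}
Let $X$ be a locally compact Hausdorff space of finite covering dimension, and let $G$ act compatibly on $X$ and on a $C_0(X)$-algebra $A$. Then \eqref{eq:HW} holds with
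\[
\dstab=\sup\{\dimnuc(A_x\rtimes H)\colon x\in X,\ H\le G_x\}.
\]
\end{Thm}

\subsection{Solvable groups and basic series}

A group is \emph{locally normal} if each finite subset lies in a finite normal subgroup. Finite groups and torsion abelian groups are examples.

\begin{Def}
A group is \emph{basic} if it is torsion-free abelian or locally normal. A \emph{basic series of length $k$} for $G$ is a chain $\{e\}=G_0\le\dots\le G_k=G$ of normal subgroups of $G$ in which each $G_i/G_{i-1}$ is basic. The Hirsch length $h(G)$ is then the sum of the ranks of the torsion-free abelian quotients.
\end{Def}

Groups with a basic series are amenable. By intersection, their subgroups have basic series of the same length, and no larger Hirsch length. Every virtually solvable group has a basic series: take the derived series of a solvable normal subgroup of finite index, and split each abelian quotient along its torsion subgroup. If $Q$ has a basic series and $F$ is finite, then so does $F\wr Q$, because $\bigoplus_QF$ is locally normal.

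\section{Tame sets and a uniform dimension}\label{sec:tame}

In this section we reformulate the problem in a way that suits induction. The maps $\Lambda_U$ disappear, and the bound in (Ca) is required to be independent of the space.

\begin{Def}
Let $X$ be a compact Hausdorff $G$-space, $\cV$ a finite open cover of $X$, $L$ a scale, and $B\Subset G$. A set $Y\subseteq X$ is \emph{$(L,B,\cV)$-tame} if there is a locally constant \emph{labeling} $\ell\colon Y\to\cV$ such that:
\begin{itemize}
\item[(In)] $\ell(gy)=\ell(y)$ whenever $g\in L$ and $y,gy\in Y$;
\item[(Bo)] $\ell^{-1}(V)\subseteq BV$ for every $V\in\cV$.
\end{itemize}
\end{Def}

\begin{Def}
We call $B\Subset G$ a \emph{$(d,n)$-bound} for a scale $L$ if, for every $(G,d)$-space $X$ and every finite open cover $\cV$ of $X$, the space $X$ is a union of $n+1$ closed $(L,B,\cV)$-tame sets. We let $\Delta_G(d)$ be the infimum of all $n$ for which every scale has a $(d,n)$-bound.
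\end{Def}

Clearly $\Delta_G(d)$ is nondecreasing in $d$. It is at most the supremum of $\Delta_H(d)$ over the finitely generated subgroups $H\le G$.

\begin{Lemma}\label{lem:tame}\
\begin{enumerate}
\item Subsets of tame sets are tame, and a closed tame set has an open tame neighborhood, with the same parameters. Hence bounds may equally be defined using open sets.
\item Let $F\Subset G$ be nonempty. If $Y$ is $(F^{-1}LF,B,\cV)$-tame and is open or closed, then $FY$ is $(L,FB,\cV)$-tame.
\item To show that $B$ is a $(d,n)$-bound, it suffices to consider metrizable spaces.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Labelings restrict to subsets. If $Y$ is closed, the fibers $Y_V=\ell^{-1}(V)$ are compact. They satisfy $Y_V\subseteq BV$, and $LY_V\cap Y_{V'}=\varnothing$ for $V\ne V'$. Small neighborhoods of the fibers satisfy the same conditions. Finally, a finite open cover can be shrunk to a closed cover.

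(2) Give $fy$ the label $\ell(y)$. If $gfy=f'y'$ with $g\in L$, then $y'\in F^{-1}LFy$, so $\ell(y')=\ell(y)$. Thus the new labeling is well defined and satisfies (In). Its fibers $FY_V\subseteq FBV$ are all open or all closed, so it is locally constant.

(3) Given $X$ and $\cV$, take a partition of unity $(\xi_V)$ subordinate to $\cV$. By \cite[Lemma 1.3]{HW17}, it lies in a separable invariant subalgebra of $C(X)$ of nuclear dimension at most $d$. The spectrum of this subalgebra is a metrizable $(G,d)$-space, and is a factor of $X$. Sets in the factor which are tame for the cover by the sets $\{\xi_V>0\}$ pull back to sets which are tame for $\cV$.
\end{proof}

\begin{Prop}\label{prop:compare}
Let $\alpha$ be an action of $G$ on a locally compact Hausdorff space $X$. Then
\[
\dimltc(\alpha)\le\Delta_G(\dim(X^+))\qquad\text{and}\qquad\asdim(X,\mathcal E_\alpha)\le\Delta_G(0).
\]
Moreover, every Borel action of $G$ on a standard Borel space has Borel asymptotic dimension at most $\Delta_G(0)$.
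\end{Prop}

\begin{proof}
Let $d=\dim(X^+)$, and suppose that $d$ and $n=\Delta_G(d)$ are finite. Fix a scale $L$ and a compact set $K\subseteq X$. Let $B_0$ be a $(d,n)$-bound for $L^3$, and set $B=LB_0$ and $M=|B|$.

Let $\cV$ be a finite open cover of $X$. Each $x\in X$ has an open neighborhood $W_x\subseteq X$ such that:
\begin{itemize}
\item[(a)] if $g\in B^{-1}LB$ and $gW_x\cap W_x\ne\varnothing$, then $gx=x$;
\item[(b)] if $b\in B$ and $bx\in V\in\cV$, then $bW_x\subseteq V$.
\end{itemize}
Put $W_\infty=X^+\setminus B^{-1}K$, and let $\cW$ be a finite subcover of $(W_x)_{x\in X^+}$. By Lemma \ref{lem:tame}, there is an open cover $Y_0,\dots,Y_n$ of $X^+$ such that each $LY_i$ is $(L,B,\cW)$-tame. Let $\cU$ consist of the fibers of the labelings of the sets $LY_i$, omitting those labeled $W_\infty$. Then (Mu) holds. Condition (Lo) follows from (In), because $BW_\infty\cap K=\varnothing$.

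If $U\in\cU$ has label $W_x$, then $U\subseteq BW_x$, and we set $\Lambda_U(bw)=bx$ for $b\in B$ and $w\in W_x$. If $gbw=b'w'$ with $g\in L$, then $gbx=b'x$ by (a). Hence $\Lambda_U$ is well defined and locally constant, and it satisfies (Eq). Condition (Th) follows from (b), and (Ca) is clear.

For the other two claims, let $n=\Delta_G(0)<\infty$. Let $\mathcal B$ be the Boolean algebra of all subsets of $X$ or, for a Borel action, of all Borel subsets. Its Stone space $\widehat X$ is a $(G,0)$-space containing $X$ as an invariant subset. The traces on $X$ of the clopen subsets of $\widehat X$ are the members of $\mathcal B$.

Let $B$ be a $(0,n)$-bound for $L$. The graph on $X$ that joins $x$ to $gx$ whenever $g\in B^{-1}LB$ and $gx\ne x$ has bounded degree. It therefore has a proper coloring with finitely many color classes, all in $\mathcal B$ (see \cite{KST} for the Borel case). These classes define a clopen partition $\cV$ of $\widehat X$. By Lemma \ref{lem:tame}(1), $\widehat X$ is covered by $n+1$ clopen $(L,B,\cV)$-tame sets.

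Let $Y$ be one of them, and suppose that $y,gy\in Y\cap X$ with $g\in L$. Then $y=bv$ and $gy=b'v'$, where $b,b'\in B$ and $v,v'$ both lie in the color class $\ell(y)$. Since $v'\in B^{-1}LBv$, we get $v'=v$. So each $L$-component of $Y\cap X$ lies in a set $Bv$. This proves both claims; for the description of Borel asymptotic dimension by such covers, see \cite[Section 3]{CJMST}.
\end{proof}

\section{General position and markers}\label{sec:GP}

Throughout this section, $X$ is a metrizable $(G,d)$-space. We shall make our constructions with clopen subsets of invariant zero dimensional subspaces, and then extend them to $X$. The first lemma is an invariant form of Ostrand's decomposition (\cite{Ost}). Its proof is the general position argument used in \cite[Section 3]{Sza} and \cite[Section 8]{HW}.

\begin{Lemma}\label{lem:Xj}
There are dense invariant subspaces $X_0,\dots,X_{d+1}$ of $X$, each with a base of clopen sets, such that every point of $X$ lies in all but at most $d$ of them.
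\end{Lemma}

\begin{proof}
We construct the complements $Z_j$ one at a time. They will be invariant $F_\sigma$ sets whose intersections $Z_J=\bigcap_{i\in J}Z_i$ satisfy $\dim(Z_J)\le\max\{d-|J|,-1\}$. Here $Z_\varnothing=X$.

Suppose that $Z_i$ has been chosen for $i<j$. For each $J\subseteq\{0,\dots,j-1\}$ with $Z_J\ne\varnothing$, choose $F_J\subseteq Z_J$ as in Lemma \ref{lem:dim}(2). The sets $F_J$ are $F_\sigma$ in $X$, so their union has dimension at most zero. Take a countable base of $X$ whose boundaries miss this union, and let $Z_j$ be the union of all translates of these boundaries.

Each boundary meets a nonempty $Z_J$ in a set of dimension less than $\dim(Z_J)$. So does each translate, since $Z_J$ is invariant. The required estimate now follows from Lemma \ref{lem:dim}(1). The chosen base restricts to a base of clopen sets of $X_j=X\setminus Z_j$, and $X_j$ is dense by Baire's theorem.
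\end{proof}

We keep the notation $X_j$ from now on. Note that $X_0,\dots,X_d$ already cover $X$.

\begin{Lemma}\label{lem:sharp}
Fix $j$ and a finite open cover $\cV$ of $X$.
\begin{enumerate}
\item For $U$ relatively open in $X_j$, the open set $U^\sharp=X\setminus\overline{X_j\setminus U}$ satisfies $U\subseteq U^\sharp\subseteq\overline U$. If $gU_1\cap U_2=\varnothing$, then $gU_1^\sharp\cap U_2^\sharp=\varnothing$.
\item There is a locally constant map $\lambda_j\colon X_j\to\cV$ with $\overline{\lambda_j^{-1}(V)}\subseteq V$ for all $V\in\cV$.
\item Let $W$ be relatively open in $X_j$. Suppose that $\ell\colon W\to\cV$ is locally constant and satisfies \textup{(In)}, and that $\ell(x)\in\lambda_j(B^{-1}x)$ for all $x\in W$. Then $W$ lies in an open $(L,B,\cV)$-tame subset of $X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) holds because $U^\sharp\cap X_j=U$ and $X_j$ is dense and invariant.

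For (2), choose a closed cover $(K_V)$ of $X$ and open sets $V'$ with $K_V\subseteq V'\subseteq\overline{V'}\subseteq V$. Insert a clopen subset of $X_j$ between $K_V\cap X_j$ and $V'\cap X_j$, and make these sets disjoint.

For (3), we have $\ell^{-1}(V)\subseteq B\lambda_j^{-1}(V)$, and hence $\ell^{-1}(V)^\sharp\subseteq BV$. By (1), the sets $\ell^{-1}(V)^\sharp$ are the fibers of a labeling of their union.
\end{proof}

\begin{Cor}\label{cor:finite}
If $G$ is locally finite, then $\Delta_G(d)\le d$.
\end{Cor}

\begin{proof}
We may assume that $G$ is finite. Order $\cV$ linearly. For $j=0,\dots,d$, apply Lemma \ref{lem:sharp}(3) with $W=X_j$, $L=B=G$ and $\ell(x)=\min\lambda_j(Gx)$.
\end{proof}

The next lemma is a variant of the usual greedy construction of markers.

\begin{Lemma}\label{lem:marker}
Let $S$ be a scale. Let $T\Subset G$ be symmetric, and suppose that $T=T_1\cup\dots\cup T_p$ with $T_aT_a^{-1}\subseteq S$ for all $a$. Let $O\subseteq X$ be the open set of points fixed by no element of $T$. Then for each $j$ there are $T$-independent relatively open sets $C_0,\dots,C_p\subseteq X_j$ with
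\[
O\cap X_j\subseteq S(C_0\cup\dots\cup C_p).
\]
If $O$ is replaced here by a compact subset of $O$, the sets $C_c$ can be taken clopen in $X_j$.
\end{Lemma}

\begin{proof}
Cover $O$ by open sets $D_1',D_2',\dots$ whose closures lie in $T$-independent open sets. By Lemma \ref{lem:dim}(4), each $D_i'\cap X_j$ lies in a $T$-independent clopen subset $D_i$ of $X_j$.

Start with all $C_c$ empty, and run through the pairs $(i,c)$ in lexicographic order. At stage $(i,c)$, add to $C_c$ the set
\[
D_i\setminus\bigl(TC_c\cup S(C_0\cup\dots\cup C_p)\bigr).
\]
At every stage the sets $C_c$ are clopen and $T$-independent, and $SC_c\cap C_{c'}=\varnothing$ for $c\ne c'$.

We claim that $D_i\subseteq S(C_0\cup\dots\cup C_p)$ after stage $(i,p)$. Suppose that $y\in D_i$ is a counterexample. Then for each $c$, the point $y$ was rejected because it lay in $TC_c$. Choose $t_c\in T$ with $t_cy\in C_c$. Two of the $p+1$ elements $t_c$ lie in the same $T_a$. This gives $c\ne c'$ with $t_{c'}y\in St_cy\subseteq SC_c$, a contradiction.

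Taking unions over all stages proves the first statement. A compact subset of $O$ is covered by finitely many $D_i'$, so in that case we can stop at a finite stage.
\end{proof}

\section{Actions of the integers}\label{sec:Z}

This section proves the base case of the induction. The bound has to be exact, since it will be iterated.

\begin{Prop}\label{prop:Z}
We have $\Delta_\Z(d)\le d+1$.
\end{Prop}

\begin{proof}
Let $L=[-r,r]\cap\Z$ with $r\ge1$, and set
\[
m=3(d+1),\qquad s=2r(d+2),\qquad R=(m+1)(2s+1).
\]
We show that $B=[-3R,3R]\cap\Z$ is a $(d,d+1)$-bound for $L$. Let $X$ be a metrizable $(\Z,d)$-space with generating homeomorphism $\tau$, and let $\cV$ be a linearly ordered finite open cover. Let $O$ be the invariant open set of points fixed by none of $\tau,\dots,\tau^R$.

\step{1} There is a continuous function $f\colon O\to[0,1]$ such that, for each $x\in O$, we have $|f(\tau x)-f(x)|\le1/s$ and $f$ takes both of the values $0$ and $1$ on $\{\tau^nx\colon|n|\le R\}$.

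To see this, let $S=[-R,R]\cap\Z$ and $T=S\setminus\{0\}$. Apply Lemma \ref{lem:marker} with $p=2$ for $j=0,\dots,d$, and then Lemma \ref{lem:sharp}(1). We get $m$ open $T$-independent sets whose union $C$ satisfies $SC=O$. Shrinking the finite open cover $(\tau^nC)_{n\in S}$ of $O$ gives a set $C'\subseteq C$, closed in $O$, with $SC'=O$. Let $f_0\colon O\to[0,1]$ be continuous, equal to $1$ on $C'$ and to $0$ off $C$. Put
\[
f(x)=\max_{|n|\le s}\,(1-|n|/s)f_0(\tau^nx).
\]
Only the claim about the value $0$ needs an argument. The points $\tau^nx$ with $0\le n<R$ visit $C$ at most $m$ times. So some block of $2s+1$ consecutive times has no visit, and $f$ vanishes at its center.

\step{2} We choose clopen sets $W_j\subseteq X_j$, for $j=0,\dots,d+1$, which cover $X$.

Let $\lambda_j$ be as in Lemma \ref{lem:sharp}(2). Call $x\in X_j$ \emph{repetitive} if
\[
\lambda_j(\tau^qx)=\lambda_j(x)=\lambda_j(\tau^{-q}x)\quad\text{for some }1\le q\le R .
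\]
Let $P_j$ be the set of $x\in X_j$ such that $\tau^nx$ is repetitive for all $|n|\le R$. It is clopen in $X_j$ and contains $X_j\setminus O$.

Let $J_j=\bigl(\frac j{d+2},\frac{j+1}{d+2}\bigr)$, and let $J_j'$ be its closed middle half, which has length $r/s$. By Lemma \ref{lem:dim}(4), there is a clopen set $W_j'\subseteq X_j$ with
\[
\{x\in X_j\setminus P_j\colon f(x)\notin J_j\}\subseteq W_j'\subseteq\{x\in X_j\setminus P_j\colon f(x)\notin J_j'\}.
\]
Set $W_j=P_j\cup W_j'$. Each $x\in X$ lies in $X_j$ for at least two values of $j$. If $x\in X_j\setminus W_j$, then $x\in O$ and $f(x)\in J_j$, which happens for at most one $j$. So the sets $W_j$ cover $X$.

\step{3} Fix $j$ and $x\in W_j$. Let $I(x)$ be the smallest interval of integers, possibly infinite, containing the $L$-component of $0$ in $\{n\colon\tau^nx\in W_j\}$. Let $I^\circ(x)$ consist of those $n$ for which $n-R$ and $n+R$ lie in $I(x)$. We claim that $\tau^nx$ is repetitive for every $n\in I^\circ(x)$.

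If not, then $\tau^ix\notin P_j$ for all $|i-n|\le R$. In particular, $x\in O$. In this range of $i$, the sequence $f(\tau^ix)$ passes between $0$ and $1$ in steps of size at most $1/s$. So it lies in $J_j'$ for $r$ consecutive values of $i$. For these values $\tau^ix\notin W_j$, which contradicts the definition of $I(x)$.

It follows that each value of $n\mapsto\lambda_j(\tau^nx)$ on $I^\circ(x)$ is taken on every block of $R$ consecutive integers in $I^\circ(x)$. Indeed, we can move towards the block in jumps of length at most $R$ without changing the value, and no such jump passes over the block.

\step{4} For $x\in W_j$, let $I^*(x)=I(x)$ if $|I(x)|<3R$, and let $I^*(x)=I^\circ(x)$ otherwise. Define
\[
\ell(x)=\min\{\lambda_j(\tau^nx)\colon n\in I^*(x)\}.
\]
If $i\in L$ and $x,\tau^ix\in W_j$, then $I(\tau^ix)=I(x)-i$. So $\ell$ satisfies (In).

If $|I(x)|<3R$, then $I(x)\subseteq B$. Otherwise $I(x)\cap B$ contains a block of $3R$ consecutive integers, and by Step (3) the minimum may be computed on the middle third of any such block. In both cases, $\ell(x)$ is one of the values $\lambda_j(\tau^nx)$ with $n\in B$, and it is determined by these values together with $I(x)\cap B$. The latter set depends only on which of the points $\tau^nx$ with $|n|\le3R+r$ lie in $W_j$. Hence $\ell$ is locally constant.

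By Lemma \ref{lem:sharp}(3), each of the $d+2$ sets $W_j$ lies in an open $(L,B,\cV)$-tame set.
\end{proof}

\section{Group extensions and the bound on $\dimltc$}\label{sec:ext}

Our aim in this section is the following theorem.

\begin{Thm}\label{thm:ltc}
Let $G$ be a group with a basic series and $h(G)<\infty$. Then $\Delta_G(d)\le d+h(G)$ for all $d$. Consequently, every action $\alpha$ of $G$ on a locally compact Hausdorff space $X$ satisfies
\[
\dimltc(\alpha)\le\dim(X^+)+h(G)\qquad\text{and}\qquad\asdim(X,\mathcal E_\alpha)\le h(G).
\]
\end{Thm}

The proof comes after two lemmas and a proposition. In these, $d$ is fixed, $G$ is any group, and $N$ is a basic normal subgroup of $G$ with $h(N)<\infty$. The point of both lemmas is that the number of sets does not depend on $F$.

\begin{Lemma}\label{lem:one}
For each $g\in G$ there is $m_g$ such that, for every scale $F\subseteq N$, there is $E_g\Subset N$ with the following property. Let $K$ be a compact subset of a metrizable $(G,d)$-space $X$, with $gx\notin E_gx$ for all $x\in K$. Then $K$ is covered by $m_g$ closed sets $C$ satisfying
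\begin{equation}\label{eq:indep}
gFC\cap FC=\varnothing .
\end{equation}
\end{Lemma}

\begin{proof}
It suffices to cover each $K\cap X_j$, for $j=0,\dots,d$, by relatively open subsets of $X_j$ which satisfy \eqref{eq:indep} and whose number depends only on $g$. We can then apply Lemma \ref{lem:sharp}(1) and shrink the resulting open cover of $K$.

We use Lemma \ref{lem:marker} with $T=T_+\cup T_+^{-1}$, where $T_+\Subset Ng$ depends only on $g$ and $F$. Define $E_g$ by $T_+=E_g^{-1}g$. The hypothesis on $K$ then says that no element of $T$ fixes a point of $K$.

\smallskip\noindent\textit{Case 1: $N$ is torsion-free abelian.} Identify $N\otimes\Q$ with $\Q^r$, equipped with the maximum norm. Conjugation by $g$ is given by a matrix $a\in GL_r(\Q)$. Let $\kappa=\max\{\|a\|,\|a^{-1}\|\}$, and let $q_0\ge1$ be a common denominator of the entries of $a$ and $a^{-1}$. Choose positive integers $q$ and $R$ such that $F$ is contained in the scale
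\[
S=\{v\in N\cap q^{-1}\Z^r\colon\|v\|\le R\}.
\]
Let $T_+=S^2gS^2$. Every element of $T$ has the form $vg^{\pm1}$, with $v\in N\cap(qq_0)^{-1}\Z^r$ and $\|v\|\le2(1+\kappa)R$.

Cut the ball of that radius into cubes of side at most $R$. Sort the elements $vg^{\pm1}$ by the sign, by the class of $v$ modulo $q^{-1}\Z^r$, and by the cube containing $v$. This writes $T$ as a union of
\[
p=2q_0^r\lceil4(1+\kappa)\rceil^r
\]
sets. If $t$ and $t'$ lie in the same set, then $tt'^{-1}=v-v'\in S$. Let $C_0,\dots,C_p$ be given by Lemma \ref{lem:marker}. The sets $SC_c$ cover $K\cap X_j$, and they satisfy \eqref{eq:indep} because $(FS)^{-1}gFS\subseteq T$. The number $p$ does not depend on $F$.

\smallskip\noindent\textit{Case 2: $N$ is locally normal.} Choose a finite normal subgroup $H$ of $N$ containing $F$. The products $H_t=\prod_{|i|\le t}g^iHg^{-i}$ are again finite normal subgroups of $N$. Put $p=2|H|$, $S=H_p$ and $T_+=SgS$. Each of the two sets
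\[
Sg^{\pm1}S=S\cdot g^{\pm(p+1)}Hg^{\mp(p+1)}\cdot g^{\pm1}
\]
is a union of at most $|H|$ right cosets of $S$. So Lemma \ref{lem:marker} gives clopen sets $C_0,\dots,C_p\subseteq X_j$. The sets $SC_c$ show that the following holds for $t=p$:
\begin{quote}
$K\cap X_j$ is covered by $H_t$-invariant clopen sets $A_0,\dots,A_t\subseteq X_j$ with $gA_c\cap A_c=\varnothing$ for all $c$.
\end{quote}

Suppose that this holds for some $t\ge3$. We may take the $A_c$ disjoint. Move each $y\in A_t$ into the first of $A_0,A_1,A_2$ that contains neither $gy$ nor $g^{-1}y$. The points $g^{\pm1}y$ are not themselves moved, so the condition $gA_c\cap A_c=\varnothing$ is preserved. The new sets are Boolean combinations of the old sets $A_c$ and $g^{\pm1}A_c$. They are therefore clopen and $H_{t-1}$-invariant, and the statement holds for $t-1$.

At $t=2$ we are left with three sets. They are $F$-invariant, so they satisfy \eqref{eq:indep}.
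\end{proof}

\begin{Lemma}\label{lem:many}
Suppose that $n=\Delta_N(d)<\infty$. For each scale $L\subseteq G$ there is $m$ such that, for every scale $F\subseteq N$, there is $B\Subset N$ with the following property. If $X$ is a metrizable $(G,d)$-space and $\cV$ is a finite open cover, then $X$ is covered by $m$ closed sets $C$ for which $FC$ is $(L,B,\cV)$-tame.
\end{Lemma}

\begin{proof}
Let $m=(n+1)\prod_{g\in L}(m_g+1)$. Given $F$, take the sets $E_g$ from Lemma \ref{lem:one}. Let $E\subseteq N$ be a scale containing $(gFg^{-1})E_gF$ for all $g\in L$. Let $B_0\Subset N$ be a $(d,n)$-bound for $FEF$ in the group $N$, and put $B=FB_0$.

Given $X$ and $\cV$, Lemma \ref{lem:tame}(2) provides a closed cover $Y_0,\dots,Y_n$ such that each $FY_i$ is $(E,B,\cV)$-tame. Let $\ell_i$ be its labeling. For $g\in L$, consider the compact set on which invariance under $g$ fails:
\[
A_g=\bigcup_{i=0}^n\{x\colon x,gx\in FY_i\text{ and }\ell_i(gx)\ne\ell_i(x)\}.
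\]
By (In), we have $gx\notin Ex$ for $x\in A_g$. It follows that $gy\notin E_gy$ for $y\in FA_g$. Indeed, if $y=fx$ with $f\in F$, and $gy\in E_gy$, then $gx=(gf^{-1}g^{-1})gy\in Ex$.

The condition $gy\notin E_gy$ is open, so it holds on a compact neighborhood $K_g$ of $FA_g$. Let $\mathcal C_g$ be the closed cover of $X$ consisting of the $m_g$ sets that Lemma \ref{lem:one} gives for $K_g$, together with $X\setminus\operatorname{int}(K_g)$. Each $C\in\mathcal C_g$ satisfies either \eqref{eq:indep} or $FC\cap A_g=\varnothing$. In both cases, there is no $x\in A_g$ with $x,gx\in FC$.

The sets $C=Y_i\cap\bigcap_{g\in L}C_g$, with $0\le i\le n$ and $C_g\in\mathcal C_g$, form a cover by $m$ closed sets. For each of them, the restriction of $\ell_i$ to $FC$ satisfies (In) for $L$.
\end{proof}

\begin{Prop}\label{prop:ext}
If $\Delta_N(d)<\infty$, then $\Delta_G(d)\le\Delta_{G/N}(\Delta_N(d))$.
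\end{Prop}

\begin{proof}
Write $Q=G/N$, $n=\Delta_N(d)$ and $n'=\Delta_Q(n)$. We may assume that $n'$ is finite. Fix a scale $L\subseteq G$.

\step{1} Choose a nonempty $D\Subset G$ whose image in $Q$ is an $(n,n')$-bound for the image of $L$. Set $L'=D^{-1}LD$. Let $F_1\subseteq F_2\subseteq\cdots$ be scales with union $N$. Apply Lemma \ref{lem:many} to $L'$. It gives a number $m$ and, for each scale $F_\nu^\nu$, a set $B_\nu\Subset N$.

We claim that some $DB_\nu$ is a $(d,n')$-bound for $L$. Suppose not. Then for each $\nu$ there are a metrizable $(G,d)$-space $X_\nu$ and a finite open cover $\cV_\nu$ such that $X_\nu$ is not a union of $n'+1$ closed $(L,DB_\nu,\cV_\nu)$-tame sets. Define a compact Hausdorff space $\Omega$ by
\[
C(\Omega)=\Bigl(\prod_\nu C(X_\nu)\Big/\bigoplus_\nu C(X_\nu)\Bigr)^N .
\]
The group $G$ acts on functions by $(g\cdot\phi)(x)=\phi(g^{-1}x)$, and it acts on $\Omega$ through $Q$. Any finite partition of unity on $\Omega$ lifts to a sequence of partitions of unity on the spaces $X_\nu$.

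\step{2} We recall a standard construction (cf.\ \cite[Lemma 3.15]{HW}). Let $C$ be closed and let $O\supseteq F_j^jC$ be open, in some $X_\nu$. Then there is a continuous function $\phi\colon X_\nu\to[0,1]$ which equals $1$ on $C$, vanishes off $O$, and satisfies $\|u\cdot\phi-\phi\|\le1/j$ for $u\in F_j$. Indeed, take a Urysohn function $\phi_0$ which equals $1$ on $C$ and vanishes off $\bigcap_{u\in F_j^j}uO$, and set
\[
\phi(x)=\max_{0\le i\le j}\ \max_{u\in F_j^i}\ (1-i/j)\,\phi_0(ux).
\]

\step{3} We show that $\dim(\Omega)\le n$.

By the definition of $n$ and Lemma \ref{lem:tame}(2), for each $j$ there is $B_j'\Subset N$ with the following property. For any $(N,d)$-space and any finite open cover $\cV$, the space is covered by $n+1$ closed sets $Y$ for which $F_j^jY$ is $(F_j,B_j',\cV)$-tame.

Let $\xi_1,\dots,\xi_s$ be a partition of unity subordinate to a given finite open cover of $\Omega$, with lifts $\xi_{i,\nu}$. Since the $\xi_i$ are $N$-invariant, we can choose $j(\nu)\to\infty$ so slowly that, for all large $\nu$,
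\[
\|b\cdot\xi_{i,\nu}-\xi_{i,\nu}\|\le\frac1{4s}\qquad\text{for all } i \text{ and all } b\in B'_{j(\nu)}.
\]

Fix such a $\nu$ and write $j=j(\nu)$. Apply the property of $B_j'$ to the cover of $X_\nu$ by the sets $\{\xi_{i,\nu}>1/(2s)\}$. We obtain closed sets $Y_0,\dots,Y_n$ covering $X_\nu$, and open tame sets $O_l\supseteq F_j^jY_l$. Let $O_{l,1},\dots,O_{l,s}$ be the fibers of the labeling of $O_l$. By (Bo), we have $\xi_{i,\nu}\ge1/(4s)$ on $O_{l,i}$.

Take the function from Step (2) for $Y_l$ and $O_l$. Let $\eta_{l,i,\nu}$ be its product with the characteristic function of $O_{l,i}$. This product is continuous, as $O_l$ is the disjoint union of the open sets $O_{l,i}$. By (In), it still changes by at most $1/j$ under $F_j$. The sequences $(\eta_{l,i,\nu})_\nu$ therefore define positive elements $\eta_{l,i}\in C(\Omega)$. They satisfy
\[
\sum_{l,i}\eta_{l,i}\ge1,\qquad\eta_{l,i}\le4s\,\xi_i,\qquad\eta_{l,i}\eta_{l,i'}=0\ \text{ for }i\ne i'.
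\]
So the sets $\{\eta_{l,i}>0\}$ cover $\Omega$, refine the given cover, and have multiplicity at most $n+1$.

\step{4} By the choice of $B_\nu$, each $X_\nu$ is covered by closed sets $C_{1,\nu},\dots,C_{m,\nu}$ such that $F_\nu^\nu C_{c,\nu}$ lies in an open $(L',B_\nu,\cV_\nu)$-tame set $U_{c,\nu}$. Let $\phi_{c,\nu}$ be the function from Step (2) for $C_{c,\nu}$ and $U_{c,\nu}$, with $j=\nu$. As $m$ does not depend on $\nu$, we obtain $\phi_1,\dots,\phi_m\in C(\Omega)$ with $\max_c\phi_c=1$. Let $\cW$ be the open cover of $\Omega$ by the sets $\{\phi_c>1/2\}$.

By Step (3), $\Omega$ is a $(Q,n)$-space. So it is covered by $n'+1$ open $(L,D,\cW)$-tame sets. Take a partition of unity $(\psi_{l,c})$, with $0\le l\le n'$ and $1\le c\le m$, subordinate to the fibers of their labelings. Conditions (In) and (Bo) give
\begin{equation}\label{eq:relations}
\psi_{l,c}\,(g\cdot\psi_{l,c'})=0\quad(g\in L,\ c\ne c'),\qquad
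\psi_{l,c}\prod_{b\in D}\bigl(\tfrac12-b\cdot\phi_c\bigr)_+=0 .
\end{equation}

\step{5} Lift $(\psi_{l,c})$ to partitions of unity $(\psi_{l,c,\nu})$, and put $\theta=1/(m(n'+1))$. Fix $\nu$ so large that the lifts of the two products in \eqref{eq:relations} have norms less than $\theta^2$ and $2^{-|D|}\theta$, respectively. The closed sets $K_{l,c}=\{\psi_{l,c,\nu}\ge\theta\}$ cover $X_\nu$, and
\[
K_{l,c}\cap LK_{l,c'}=\varnothing\ \text{ for }c\ne c',\qquad K_{l,c}\subseteq DU_{c,\nu}.
\]
By Lemma \ref{lem:tame}, the second relation shows that each $K_{l,c}$ is $(L,DB_\nu,\cV_\nu)$-tame. By the first, so is $\bigcup_cK_{l,c}$ for each $l$. These $n'+1$ sets contradict the choice of $X_\nu$ and $\cV_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ltc}]
Propositions \ref{prop:Z} and \ref{prop:ext}, with $N=\Z$, give $\Delta_{\Z^r}(d)\le d+r$ by induction on $r$. Passing to finitely generated subgroups and using Corollary \ref{cor:finite}, we get $\Delta_N(d)\le d+h(N)$ for every basic group $N$.

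Now induct on the length of a basic series for $G$. With $N=G_1$, Proposition \ref{prop:ext} gives
\[
\Delta_G(d)\le\Delta_{G/N}(d+h(N))\le d+h(N)+h(G/N)=d+h(G).
\]
The remaining statements follow from Proposition \ref{prop:compare}.
\end{proof}

\begin{Cor}\label{cor:borel}
Let $G$ be as in Theorem \ref{thm:ltc}. Every Borel action of $G$ on a standard Borel space has Borel asymptotic dimension at most $h(G)$, and its orbit equivalence relation is hyperfinite.
\end{Cor}

\begin{proof}
The bound follows from Proposition \ref{prop:compare}. Finite Borel asymptotic dimension implies hyperfiniteness by \cite[Theorem 1.7]{CJMST}.
\end{proof}

\begin{Exl}\label{ex:sharp}
The bound on $\dimltc$ is sharp. Let $\Z^h$ act freely on a Cantor set $Z$ and trivially on $[0,1]^d$. We show that the product action on $X=[0,1]^d\times Z$ has $\dimltc=d+h$.

Suppose that $\dimltc\le n$. Take $L=\{-1,0,1\}^h$ and $K=X$, and a cover $\cV$ whose members project to sets of diameter less than $1/3$ in $[0,1]^d$. Let $M$, $\cU$ and $\Lambda_U$ be as in the definition, and fix $z\in Z$. For $U\in\cU$, let $\widetilde U$ be the set of $(t,v)\in[0,1]^d\times[0,M]^h$ such that $(t,gz)\in U$ for all $g\in\Z^h$ with $\|g-v\|_\infty\le1/2$. By (Lo) and (Mu), these sets form an open cover of the box, of multiplicity at most $n+1$.

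By (Eq), the point $g^{-1}\Lambda_U(t,gz)$ does not depend on the choice of such a $g$. It is thus constant on each connected component of $\widetilde U$. On a component, (Th) shows that $t$ varies by less than $2/3$, while (Ca) and freeness show that at most $M$ values of $g$ occur. So no component meets two opposite faces of the box. Lebesgue's covering theorem now gives $n\ge d+h$.
\end{Exl}

\section{Stabilizers and nuclear dimension}\label{sec:nuc}

We now turn to crossed products, and prove the following theorem.

\begin{Thm}\label{thm:nuc}
Let $G$ have a basic series of length $k$, and suppose that $h=h(G)<\infty$. Let $X$ be a locally compact Hausdorff $G$-space of finite covering dimension, and let $d=\dim(X^+)$.
\begin{enumerate}
\item For every $C_0(X)$-algebra $A$ with a compatible action of $G$,
\[
\dimnuc(A\rtimes G)+1\le(h+1)(d+h+1)(\dstab+1).
\]
\item For every circle-valued $2$-cocycle $\sigma$ on $G$,
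\[
\dimnuc(C^*(G,\sigma))+1\le2(h+1)^{2k}.
\]
\item We have $\dimnuc(C_0(X)\rtimes G)+1\le2(h+1)^{2k+1}(d+h+1)$.
\end{enumerate}
\end{Thm}

Part (1) is immediate from Theorems \ref{thm:HW} and \ref{thm:ltc}, and we use it to prove the other two. We need the following known results, in which $D$ is a simple separable unital nuclear $C^*$-algebra and $\Zh$ is the Jiang--Su algebra.

\begin{itemize}
\item[(F1)] If $D$ is infinite dimensional and has finite nuclear dimension, it is $\Zh$-stable (\cite{Win}). If $D$ is $\Zh$-stable, then $\dimnuc(D)\le1$ (\cite{CETWW}).
\item[(F2)] If $D$ is $\Zh$-stable and has a unique tracial state, then its crossed product by any action of an amenable group is $\Zh$-stable (\cite{Sato}). So are the quotients of this crossed product (\cite{TW07}).
\item[(F3)] The $C^*$-algebra of a finitely generated nilpotent group has finite nuclear dimension (\cite{EM}).
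\item[(F4)] After tensoring with the compact operators $\cK$, every twisted action on a separable $C^*$-algebra is exterior equivalent to an ordinary action (\cite[Theorem 3.4]{PR}).
\item[(F5)] The crossed product of a simple $C^*$-algebra by a finite group is a finite direct sum of simple $C^*$-algebras (\cite[Theorem 3.1]{Rie}). By (F4), the same holds for twisted crossed products of $D$ by finite groups.
\end{itemize}

\begin{Notation}\label{not:triple}
A \emph{triple} $(\Gamma,M,D)$ consists of an amenable group $\Gamma$, a normal subgroup $M$, and a quotient $D=C^*(M)/I$ by a $\Gamma$-invariant ideal $I$, such that $D$ is simple. For $M\le H\le\Gamma$, let $D[H]$ be the quotient of $C^*(H)$ by the ideal generated by $I$.

If $M\le M'\le H$ and $M'$ is normal in $H$, then $D[H]$ is a twisted crossed product of $D[M']$ by $H/M'$. The twisted action is conjugation by coset representatives (\cite[Theorem 4.1]{PR}). In particular, $D=D[M]$ is a unital subalgebra of $D[H]$.
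\end{Notation}

The next lemma is essentially known. We give a proof in the form that we need.

\begin{Lemma}\label{lem:fibers}
Let $(\Gamma,M,D)$ be a triple. Let $M'\ge M$ be a normal subgroup of $\Gamma$ such that $N=M'/M$ is basic and $h(N)<\infty$. Put $A=D[M']$.
\begin{enumerate}
\item The space $Y=\Prim(A)$ is compact Hausdorff, and $\dim(Y)\le h(N)$. Thus $A$ is a $C(Y)$-algebra with simple fibers.
\item If $D$ is finite dimensional, then each fiber has a unique tracial state, and is either finite dimensional or $\Zh$-stable.
\end{enumerate}
\end{Lemma}

\begin{proof}
Any nonzero quotient of $C^*(M')$ has a tracial state, obtained by averaging a state over $M'$. By (F1), it therefore suffices in (2) to show that each fiber has finite nuclear dimension and at most one tracial state.

\smallskip\noindent\textit{Case 1: $N$ is torsion-free abelian.} Let $\beta$ be the dual action of $\widehat N$ on $A$. Averaging over $\beta$ is a faithful expectation onto $D$, so $A$ has no nontrivial $\beta$-invariant ideals. Fix a maximal ideal $J$ and write $J_\gamma=\beta_\gamma(J)$. Then $\bigcap_\gamma J_\gamma=0$.

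Let $Z\subseteq\widehat N$ be closed. The homomorphism
\[
A\to C(Z,A/J),\qquad a\mapsto(\gamma\mapsto\beta_\gamma^{-1}(a)+J),
\]
has kernel $\bigcap_{\gamma\in Z}J_\gamma$. A pure state of its image extends to a pure state of $C(Z,A/J)$, and the extension factors through evaluation at a point. So a primitive ideal containing this kernel contains, and hence equals, some $J_\gamma$ with $\gamma\in Z$.

The continuous map $\gamma\mapsto J_\gamma$ from $\widehat N$ to $Y$ is therefore surjective and closed. So $Y$ is the quotient of $\widehat N$ by the stabilizer of $J$, which is a closed subgroup. This quotient is the dual of a subgroup of $N$, and its dimension is the rank of that subgroup. This proves (1).

If $D$ is a matrix algebra, its automorphisms are inner. Hence $A=D\otimes A_0$, where $A_0$ is the closed span of unitaries $w_u$, for $u\in N$, with $w_uw_v\in\mathbb Tw_{u+v}$. In a simple quotient of $A_0$, each $w_u$ is either central, and hence a scalar, or conjugate to $zw_u$ for some scalar $z\ne1$. So there is at most one tracial state.

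Moreover, $A_0$ is an inductive limit of algebras generated by $h(N)$ unitaries with scalar commutators. Each of these is a quotient of the $C^*$-algebra of the free two-step nilpotent group of rank $h(N)$. By (F3), $A_0$ has finite nuclear dimension, and so do the fibers of $A$.

\smallskip\noindent\textit{Case 2: $N$ is locally normal.} Write $N$ as an increasing union of finite normal subgroups $M_i/M$. Then $A$ is the closure of the union of the algebras $A_i=D[M_i]$. By (F5), each $A_i$ is a finite direct sum of simple algebras, which $M'$ permutes by conjugation. The minimal projections of $Z_i=A_i\cap Z(A)$ correspond to the orbits of this permutation action. The algebras $Z_i$ increase, and they generate a central subalgebra $C(Y')$ with $\dim(Y')=0$.

For $y\in Y'$, let $p_i$ be the minimal projection of $Z_i$ with $p_i(y)=1$. The fiber $A_y$ is the inductive limit of the algebras $p_iA_i$. Since $M'$ permutes the summands of $p_iA_i$ transitively, $p_iA_i$ has no nontrivial invariant ideals. So $A_y$ is simple. The natural map $Y\to Y'$ is then a continuous bijection from a quasi-compact space onto a Hausdorff space, and hence a homeomorphism.

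If $D$ is finite dimensional, then so is each $p_iA_i$, and it has only one $M'$-invariant tracial state. Hence $A_y$ is an AF algebra with at most one tracial state.
\end{proof}

\begin{Prop}\label{prop:triple}
Let $(\Gamma,M,D)$ be a triple such that $\Gamma/M$ has a basic series of length $k$ and $h(\Gamma/M)\le h<\infty$. Assume the following:
\begin{itemize}
\item[$(*)$] either $D$ is finite dimensional, or there is a subgroup $M_1\le M$, normal in $\Gamma$, whose image in $D$ generates a simple $\Zh$-stable algebra $D_1$ with a unique tracial state.
\end{itemize}
Then $\dimnuc(D[\Gamma])+1\le2(h+1)^{2k}$.
\end{Prop}

\begin{proof}
We induct on $k$. If $k=0$, then $\Gamma=M$ and $D[\Gamma]=D$. This algebra is either finite dimensional or a simple quotient of $D_1\rtimes\Gamma$, where $\Gamma$ acts by conjugation. By (F1) and (F2), its nuclear dimension is at most $1$.

Now let $k\ge1$. Let $N=M'/M$ be the first term of the series, and put $Q=\Gamma/M'$, $A=D[M']$ and $Y=\Prim(A)$. By (F4),
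\[
D[\Gamma]\otimes\cK\cong(A\otimes\cK)\rtimes Q
\]
for an action which is exterior equivalent to the stabilized twisted action. An exterior equivalence does not change the action on $Y$, and it passes to the actions of stabilizers on fibers (see \cite[Sections 2.5 and 2.6]{EW}). So, if $y\in Y$ is fixed by $H/M'\le Q$, then $(H,M',A_y)$ is a triple and
\[
(A_y\otimes\cK)\rtimes(H/M')\cong A_y[H]\otimes\cK .
\]

This triple satisfies $(*)$. If $D$ is finite dimensional, this follows from Lemma \ref{lem:fibers}(2), with $M_1=M'$. Otherwise we keep the same $M_1$, as the unital map $D\to A_y$ is injective. The group $H/M'$ has a basic series of length $k-1$. By induction, the action of $Q$ on $A\otimes\cK$ has $\dstab+1\le2(h+1)^{2k-2}$.

Theorem \ref{thm:nuc}(1) and Lemma \ref{lem:fibers}(1) now give
\[
\dimnuc(D[\Gamma])+1\le(h(Q)+1)(h(N)+h(Q)+1)\cdot2(h+1)^{2k-2}\le2(h+1)^{2k}.\qedhere
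\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nuc}(2) and (3)]
Let $M\le\mathbb T$ be the countable group generated by the values of $\sigma$. Let $\Gamma$ be the central extension of $G$ by $M$ defined by $\sigma$. The inclusion $M\subseteq\mathbb T$ gives a quotient $D=\mathbb C$ of $C^*(M)$, and $D[\Gamma]\cong C^*(G,\sigma)$. So (2) follows from Proposition \ref{prop:triple}.

Applying (2) to the subgroups of $G$ shows that $\dstab+1\le2(h+1)^{2k}$ when $A=C_0(X)$. Hence (3) follows from (1).
\end{proof}

\begin{Cor}\label{cor:iff}
For a group $G$ with a basic series, and in particular for a virtually solvable group, the following are equivalent:
\begin{enumerate}
\item $h(G)<\infty$;
\item $\dimnuc(C_0(X)\rtimes G)<\infty$ for every locally compact Hausdorff $G$-space $X$ of finite covering dimension.
\end{enumerate}
\end{Cor}

\begin{proof}
Theorem \ref{thm:nuc} shows that (1) implies (2). If $h(G)=\infty$, then some quotient $N=G_i/G_{i-1}$ is abelian of infinite rank, so $\dim(\widehat N)=\infty$. The algebra $C_0(G/G_i)\rtimes G$ is stably isomorphic to $C^*(G_i)$, which has $C(\widehat N)$ as a quotient. So (2) fails for the discrete space $G/G_i$.
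\end{proof}

\begin{Cor}\label{cor:class}
Let $G$ be as in Theorem \ref{thm:nuc}. Suppose that $G$ acts minimally and topologically freely on an infinite compact metrizable space $X$ of finite dimension. Then $C(X)\rtimes G$ is simple and $\Zh$-stable, has nuclear dimension at most one, and satisfies the Universal Coefficient Theorem.
\end{Cor}

\begin{proof}
Simplicity follows from \cite{AS}, and the Universal Coefficient Theorem from \cite{Tu}. The rest follows from Theorem \ref{thm:nuc} and (F1).
\end{proof}

We close with the two statements that we could not prove.

\begin{Question}\label{q:1}
In Theorem \ref{thm:nuc}, is $\dimnuc(C_0(X)\rtimes G)\le d+h$?
\end{Question}

The trivial action of $\Z^h$ on $[0,1]^d$ shows that no smaller bound is possible. Already for $G=\Z$ and $d=0$, a positive answer would contain the theorem of Brake and Winter that the Toeplitz algebra has nuclear dimension one (\cite{BW}). See \cite{EFS} for recent work on the related problem for extensions.

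\begin{Question}\label{q:2}
Do the bounds of Theorem \ref{thm:ltc} and the finiteness in Theorem \ref{thm:nuc}(3) hold for all elementary amenable groups of finite Hirsch length?
\end{Question}

Such a group has a locally finite normal subgroup with virtually solvable quotient (\cite{HL}). For Theorem \ref{thm:ltc}, it would therefore be enough to prove Lemma \ref{lem:one} for every locally finite $N$.

\end{document}
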